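\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,hyperref}
\newcommand{\CC}{\mathbb C}\newcommand{\RR}{\mathbb R}\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\PP}{\mathbb P}
\newcommand{\D}{\mathcal D}\newcommand{\M}{\mathcal M}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\disc}{disc}\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Exc}{Exc}
\numberwithin{equation}{section}
\newtheorem{theostar}{Theorem}\renewcommand{\thetheostar}{\Alph{theostar}}
\newtheorem{corstar}[theostar]{Corollary}
\newtheorem*{conj}{Conjecture}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}

\title{Brauer groups, Picard lattices and cusps for families of K3 surfaces}
\author{Claude}
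\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the order of the Brauer group and the discriminant of the Picard lattice of a non-isotrivial K3 surface over the function field of a complex curve by a polynomial in the genus of the curve. This gives function field versions of conjectures of V\'arilly-Alvarado and Shafarevich. We also prove the Green--Griffiths--Lang conjecture for the moduli spaces of polarised K3 surfaces of large degree.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Uniformity conjectures for K3 surfaces}

Let $X$ be a K3 surface over a field $K$ of characteristic zero, and let $\overline X$ be its base change to an algebraic closure. Two basic invariants of $X$ are its Picard lattice $\Pic(X)$ and its Brauer group $\Br(X)$. We write $\Br_0(X)$ for the image of $\Br(K)$ in the latter. Skorobogatov and Zarhin \cite{SZ} proved that $\Br(X)/\Br_0(X)$ is finite when $K$ is finitely generated over $\QQ$. This group is regarded as the analogue of the torsion subgroup of an elliptic curve, and the expected counterpart of the theorems of Mazur and Merel is the following.

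\begin{conj}
Let $K$ be a number field and let $X$ range over the K3 surfaces over $K$.
\begin{itemize}
\item[(i)] The order of $\Br(X)/\Br_0(X)$ is bounded.
\item[(ii)] The lattices $\Pic(X)$ fall into finitely many isometry classes.
\end{itemize}
\end{conj}

Part (i) is due to V\'arilly-Alvarado \cite{VA}, who allows the bound to depend on $\Pic(\overline X)$. Part (ii) is due to Shafarevich \cite{Sh}, who states it for $\Pic(\overline X)$. Both have stronger forms in which only $[K:\QQ]$ is fixed; see \cite{OSZ} for the relations between the variants. They are known for surfaces with complex multiplication \cite{OS}, and the $p$-primary part of (i) is known within a given one-parameter family \cite{CC}.

This paper deals with the same problem over function fields. Isotrivial surfaces have to be excluded there, since both statements fail for constant families. If the set of degenerate fibres is prescribed, one can appeal to Deligne's finiteness theorem for monodromy representations \cite{De}. The difficulty is that the number of these fibres is arbitrary, even over $\CC(t)$. The closest result we know is the geometric Frey--Mazur theorem of Bakker and Tsimerman \cite{BT}, which corresponds to Kummer surfaces of products of elliptic curves. Our main theorem covers all K3 surfaces.

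\begin{theostar}\label{main}
There is an absolute constant $C$ with the following property. Let $K$ be the function field of a complex curve of genus $g$ and let $X$ be a non-isotrivial K3 surface over $K$. Then
\[
|\Br(X)|\le C(g+1)^{42}\qquad\text{and}\qquad|\disc\Pic(X)|\le C(g+1)^{42}.
\]
In particular, for a given $g$ only finitely many lattices occur as $\Pic(X)$.
\end{theostar}

Neither a polarisation nor the lattice $\Pic(\overline X)$ is fixed here. The proof also gives the next two results.

\begin{corstar}\label{fg}
Let $K$ be a finitely generated extension of $\QQ$. The order of $\Br(X)/\Br_0(X)$ is bounded as $X$ ranges over the K3 surfaces over $K$ for which $\overline X$ cannot be defined over $\overline\QQ$.
\end{corstar}

\begin{corstar}\label{FM}
Let $E,E'$ be non-isotrivial elliptic curves over the function field of a complex curve of genus $g$. If the Galois modules $E[N]$ and $E'[N]$ are isomorphic for some integer $N>C(g+1)^8$, then $E$ and $E'$ are geometrically isogenous.
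\end{corstar}

The theorem of \cite{BT} treats prime $N$, with a bound depending only on the gonality. The polynomial bound in Corollary \ref{FM} does not supersede that uniformity.

\subsection{Main ideas of the proof}

Theorem \ref{main} comes from a statement about homological torsion in degree zero. By a \emph{transcendental family} we mean a polarised integral variation of Hodge structure of weight two with $h^{2,0}=1$, whose period map is not constant and in which no nonzero rational vector stays of type $(1,1)$ under all parallel transports.

\begin{theostar}\label{coinv}
Let $U$ be a Zariski open subset of a smooth projective curve of genus $g$, carrying a transcendental family of rank $n$ with monodromy group $\Gamma$. For every $\Gamma$-invariant lattice $T$ in the rational fibre we have
\[
|H_0(\Gamma;T)|\le C_n(g+1)^{2n}.
\]
\end{theostar}

A quotient $T/T'$ of $H_0(\Gamma;T)$ of finite order $I$ imposes the congruence condition $(\gamma-1)T\subset T'$ on all $\gamma\in\Gamma$. We call this a \emph{level structure of index $I$}.

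Our argument has a feature in common with Raimbault's work on congruence three--manifolds \cite{Ra}: a congruence condition makes the cusps negligible compared with the volume, with a power saving, so that formulas for compact spaces remain true asymptotically. In \cite[Theorem B and Section 3.1]{Ra} the cusps are counted with weights read off from their Euclidean lattices, and the formulas in question are the trace formula and the Cheeger--M\"uller equality. Here the formula is that of Gauss--Bonnet. We call a puncture of $U$ a \emph{cusp} if its local monodromy is nontrivial (possibly of finite order), and we let $\vol U$ be the integral of the Chern form of the Hodge bundle $H^{2,0}$.

\begin{theostar}\label{cusps}
There are $I_0$ and $C$, depending only on $n$, such that if the family in Theorem \ref{coinv} has a level structure of index $I\ge I_0$, then its number of cusps is at most $CI^{-1/(2n)}\vol U$.
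\end{theostar}

The estimate in \cite{Ra} is a count of double cosets, which is available because the manifolds cover a fixed orbifold. Our curves cover nothing fixed, and we need another tool. We use the Gaussian form of Kudla and Millson \cite{KM}, which is the negative of its own Fourier transform, together with Kudla's Green functions \cite{Ku}. Summing the latter over a lattice of covolume one \emph{and} over its dual gives a nonnegative function whose Laplacian is bounded above independently of the lattice. At each cusp the level structure produces a sublattice of small covolume, hence a pole of large order. So there can only be few cusps.

Several ingredients have been used before. Automorphic forms on orthogonal groups were applied to families of K3 surfaces in \cite{BKPS} and \cite{MP}, and the contribution of degenerate fibres to Kudla--Millson theta integrals was computed by Garc\'ia \cite{Ga}. Deducing hyperbolicity from a potential with large poles is the method of Nadel \cite{Na} and Hwang--To \cite{HT}, which is also followed in \cite{BT}. Imposing signs on both sides of the Poisson formula is familiar from sphere packing bounds \cite{CE}.

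\subsection{Hyperbolicity of moduli spaces}

The Green--Griffiths--Lang conjecture predicts that a projective variety of general type has a proper closed subset containing all entire curves and all subvarieties of positive dimension which are not of general type. The moduli space $\mathcal F_{2d}$ of polarised K3 surfaces of degree $2d$ is of general type for $d>61$, by Gritsenko, Hulek and Sankaran \cite{GHS}. For locally symmetric varieties the conjecture is known after passing to a cover of sufficiently high level \cite{Na,Bru}, and Hilbert modular varieties were treated in \cite{RT}. These results do not apply to $\mathcal F_{2d}$, which has branch divisors and narrow cusps for every $d$.

Let $L$ be an integral lattice of signature $(n-2,2)$ and let $\D^+$ be a component of its period domain. Let $\Gamma_L$ be the group of isometries of $L$ which preserve $\D^+$ and act trivially on $L^*/L$, and put $\M_L=\Gamma_L\backslash\D^+$. Given $D_0$, let $\Exc_L\subset\M_L$ be the union of the images of the sets $\D^+\cap\PP(M_\CC)$, where $M\subset L$ is primitive of signature $(k,2)$ with $k\ge1$ and $|\disc M|\le D_0$. Such $M$ form finitely many $\Gamma_L$-orbits, by reduction theory. So $\Exc_L$ is a finite union of special subvarieties, and it is a proper subset when $|\disc L|>D_0$.

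\begin{theostar}\label{GGL}
There is $D_0=D_0(n)$ such that for every $L$ and every projective compactification $\overline\M_L$ of $\M_L$:
\begin{itemize}
\item[(i)] every nonconstant holomorphic map $\CC\to\overline\M_L$ has its image in $\Exc_L\cup(\overline\M_L\setminus\M_L)$;
\item[(ii)] every irreducible subvariety of $\M_L$ of positive dimension which is not contained in $\Exc_L$ is of general type.
\end{itemize}
In particular the Green--Griffiths--Lang conjecture holds for the projective models of $\mathcal F_{2d}$ as soon as $2d>D_0(21)$.
\end{theostar}

\subsection{Some comments}

\subsubsection{Gonality}
The analogue of the degree of a number field is the gonality, and we do not obtain bounds in terms of the gonality alone. For the same reason we bound the discriminant of $\Pic(\overline X)$ only in terms of the genus of a field over which this lattice is defined. We prove nothing about the conjecture over number fields.

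\subsubsection{Growth in the genus}
We have not optimised the exponents, but some positive power of $g$ is needed in Theorem \ref{coinv}. Indeed, for a fixed family the cover which trivialises $T/NT$ has genus $O(N^{n^2})$ and coinvariants of order at least $N^n$.

\subsection{Outline}
Section \ref{prelim} sets up the notation and proves two lemmas on period maps. The summation formula is established in Section \ref{sum}. In Section \ref{poles} we estimate its local terms and prove Theorem \ref{cusps}. Section \ref{tors} contains the proof of Theorem \ref{coinv}, and the remaining statements are derived in Section \ref{appl}.

\section{Notation and preliminaries}\label{prelim}

The letters $c,C$ stand for positive constants depending only on an upper bound for the rank $n$. Constants implied by $O(\cdot)$, $\ll$ and $\gg$ may depend on the family. We put $dd^c=\frac i{2\pi}\partial\bar\partial$, so that $dd^c\log|f|^2$ is the current of integration on the divisor of a holomorphic function $f$. We abbreviate plurisubharmonic to psh.

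\subsection{The period domain}

Let $V_\QQ$ be a rational vector space with a symmetric bilinear form $\la\cdot,\cdot\ra$ of signature $(n-2,2)$, where $n\ge3$, and let $V=V_\QQ\otimes\RR$. For surfaces this form is the negative of the intersection form. The period domain is
\[
\D=\{[\sigma]\in\PP(V_\CC):\ \la\sigma,\sigma\ra=0,\ |\sigma|^2:=-\la\sigma,\bar\sigma\ra>0\}.
\]
Its two components are bounded symmetric domains, with invariant K\"ahler form $\omega=-dd^c\log|\sigma|^2$.

A point $x=[\sigma]$ gives an orthogonal splitting $V=V_x^+\oplus V_x^-$, where $V_x^-$ is the negative plane spanned by the real and imaginary parts of $\sigma$. For $v=v^++v^-$ we put
\[
R(v)=-\la v^-,v^-\ra=\frac{2|\la v,\sigma\ra|^2}{|\sigma|^2},\qquad
\|v\|_x^2=\la v^+,v^+\ra+R(v)=\la v,v\ra+2R(v).
\]
Thus $\|\cdot\|_x$ is the Hodge norm. We say that $v$ is a \emph{Hodge vector} at $x$ if $R(v)=0$.

Along a germ of smooth curve through $x$ we can choose the holomorphic lift $\sigma$ so that its derivative $\sigma'$ at $x$ lies in $V_x^+\otimes\CC$. Then $\omega=\frac i{2\pi}\la\sigma',\bar\sigma'\ra|\sigma|^{-2}dz\wedge d\bar z$ at $x$. Let $\xi=\sigma'/\la\sigma',\bar\sigma'\ra^{1/2}$. Differentiating $R(v)$ gives, on this tangent line,
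\begin{equation}\label{grad}
\tfrac i{2\pi}\partial R(v)\wedge\bar\partial R(v)=2R(v)\,|\la v,\xi\ra|^2\,\omega,
\qquad|\la v,\xi\ra|^2\le\la v,v\ra+R(v).
\end{equation}

The holomorphic bisectional curvature of $\D$ is nonpositive. Its holomorphic sectional curvature is largest along the discs given by subspaces of signature $(1,2)$. On these, $|\sigma|^2$ is proportional to $(\operatorname{Im}\tau)^2$ in the upper half-plane model, so $dd^c\log\omega=\omega$. (The logarithm of a volume form means that of its density in holomorphic coordinates.) Bisectional curvatures decrease on submanifolds. Hence on any $k$-dimensional complex submanifold of $\D$ we have the Ricci curvature bound
\begin{equation}\label{ricci}
dd^c\log\omega^k\ge\omega .
\end{equation}

\subsection{Lattices}

All lattices in $V$ will be real multiples of lattices in $V_\QQ$, and $\Lambda^*$ is the dual of $\Lambda$ for $\la\cdot,\cdot\ra$. We write $\covol_x$ for the covolume of a discrete subgroup in its real span, for the norm $\|\cdot\|_x$. For a lattice it does not depend on $x$.

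The form identifies $(V,\|\cdot\|_x)$ isometrically with its dual. If $P$ is a rational subspace, then $\Lambda^*\cap P^\perp$ is dual to $\Lambda/(\Lambda\cap P)$, so
\begin{equation}\label{dual}
\covol_x(\Lambda^*\cap P^\perp)=\covol_x\big(\Lambda/(\Lambda\cap P)\big)^{-1}=\covol_x(\Lambda\cap P)/\covol\Lambda .
\end{equation}
Blichfeldt's principle, applied to a ball of radius $1/2$, shows that every nonzero discrete subgroup $A\subset V$ satisfies
\begin{equation}\label{blich}
\#\{v\in A\setminus\{0\}:\|v\|_x\le1\}\ge c/\covol_x(A)-1 .
\end{equation}

\subsection{Families}\label{families}

From now on $S$ is either a connected projective manifold or $\CC$. We fix a proper closed analytic subset $Y\subset S$ and put $U=S\setminus Y$. Bounded psh functions on $U$ extend to $S$, hence are constant.

A \emph{family} on $U$ consists of a representation $\pi_1(U)\to\mathrm O(V_\QQ)$, whose image $\Gamma$ preserves a lattice, and an equivariant nonconstant holomorphic map $\widetilde U\to\D$ from the universal cover. We keep the notation $\omega$ and $R(v)$ for pullbacks by this period map. Let $V_0\subset V$ be the space of vectors which are Hodge at every point of $\widetilde U$. It is positive definite and $\Gamma$-invariant. The family is \emph{transcendental} if $V_0\cap V_\QQ=0$.

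We will use two standard facts about holomorphic maps to a bounded symmetric domain. By the Schwarz lemma, such a map from a product of discs and punctured discs is $C$-Lipschitz for the Poincar\'e metric. In particular $\vol U=\int_U\omega$ is finite when $S$ is a projective curve. Secondly, a single-valued map extends holomorphically across a hypersurface. This follows from Riemann's theorem and the maximum principle, the domain being bounded and convex.

The next lemma is a case of the theorem of the fixed part. We prove it since we also need it for $S=\CC$.

\begin{lemma}\label{fixed}
Every positive definite $\Gamma$-invariant subspace $W\subset V$ is contained in $V_0$.
\end{lemma}

\begin{proof}
Let $v_1,\dots,v_k$ be an orthonormal basis of $W$. The function $F=\sum R(v_i)$ does not depend on the basis, so it descends to $U$. Suppose that $F\not\equiv0$. Then $dd^c\log F\ge\omega$, because $\log\sum|\la v_i,\sigma\ra|^2$ is psh. By \eqref{grad} and the Cauchy--Schwarz inequality,
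\[
\tfrac i{2\pi}\partial F\wedge\bar\partial F\le2F(k+F)\,\omega .
\]
On the set $\{F>k\}$ we get $\frac i{2\pi}\partial\log F\wedge\bar\partial\log F\le4\omega\le4\,dd^c\log F$, so $-F^{-1/4}$ is psh there. Thus $-\max(F,k)^{-1/4}$ is bounded and psh on $U$, hence constant. It follows that $F$ is bounded. Being psh, it is constant. This forces $\omega=0$, whereas the period map is not constant.
\end{proof}

The space $V_0$ may be nonzero in a transcendental family, for instance when there is real multiplication. We need to know that it is not too well approximated by lattice vectors. Fix a Euclidean norm $|\cdot|$ on $V$.

\begin{lemma}\label{liouville}
If the family is transcendental and $\Lambda$ is a lattice, then $\operatorname{dist}(v,V_0)\gg|v|^{1-n}$ for all $v\in\Lambda\setminus\{0\}$.
\end{lemma}

\begin{proof}
After rescaling and enlarging $\Lambda$, we may assume that it is rational and $\Gamma$-invariant. Fix finitely many $\gamma_j\in\Gamma$ with the same linear span as $\Gamma$ in $\operatorname{End}(V)$. Given $v$, let $W$ be the span of $\Gamma v$, and choose a basis $w_1,\dots,w_r$ of $W$ among the $\gamma_jv$. We have
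\[
|w_i|\ll|v|,\qquad\operatorname{dist}(w_i,V_0)\ll\operatorname{dist}(v,V_0),\qquad|w_1\wedge\dots\wedge w_r|\gg1 .
\]
By Cramer's rule, every unit vector of $W$ lies within $O(|v|^{n-1}\operatorname{dist}(v,V_0))$ of $V_0$. If this quantity were small enough, $W$ would be positive definite, since $V_0$ is. Lemma \ref{fixed} would then give $v\in V_0$, which is excluded.
\end{proof}

\section{A summation formula for Hodge vectors}\label{sum}

In this section and the next two we fix a transcendental family on $U$.

Consider a measure $m=\sum_vm(v)\delta_v$ supported on a lattice, whose weights are periodic under a sublattice of finite index. Let $\widehat m$ be its Fourier transform for the pairing $e^{2\pi i\la v,w\ra}$. By the Poisson formula $\widehat m$ is a measure of the same kind, and $\widehat m(0)$ is the mean density of $m$. We call $m$ \emph{admissible} if it is $\Gamma$-invariant and both $m$ and $\widehat m$ are nonnegative. For instance, the counting measure $\delta_\Lambda$ of an invariant lattice is admissible, with transform $(\covol\Lambda)^{-1}\delta_{\Lambda^*}$.

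Let $\beta(s)=\int_1^\infty e^{-su}\,du/u$. For $v\neq0$, Kudla's Green function is
\[
g_v=e^{-\pi\la v,v\ra}\beta(2\pi R(v))\ \ge0 .
\]
When $v\notin V_0$, let $Z_v$ be the current of integration on the divisor of $\la v,\sigma\ra$ in $\widetilde U$. We put
\[
G_m=\sum_{v\ne0}\big(m(v)+\widehat m(v)\big)g_v,\qquad
Z(m)=\sum_{v\neq0}m(v)e^{-\pi\la v,v\ra}Z_v .
\]

\begin{prop}\label{formula}
If $m$ is admissible, then $G_m$ is a locally integrable function on $U$ and
\begin{equation}\label{ddc}
dd^cG_m+Z(m)+Z(\widehat m)=\big(m(0)+\widehat m(0)\big)\,\omega .
\end{equation}
\end{prop}

\subsection{Convergence}
From $e^s\beta(s)\le\log(1+1/s)$ we get
\[
g_v\le e^{-\pi\|v\|_x^2}\log\Big(1+\frac1{2\pi R(v)}\Big).
\]
The functions $\la v,\sigma\ra$ with $\operatorname{dist}(v,V_0)=1$ form a compact family of nonzero holomorphic functions on any coordinate ball of $\widetilde U$. Their logarithms are therefore bounded in $L^1_{\rm loc}$. By Lemma \ref{liouville}, the integral of $g_v$ over a fixed compact set is $O(e^{-\varepsilon|v|^2}\log(2+|v|))$ for some $\varepsilon>0$. The weights are bounded, so the series $G_m$ converges in $L^1_{\rm loc}(\widetilde U)$. It descends to $U$ because $m$ and $\widehat m$ are $\Gamma$-invariant.

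\subsection{Proof of \eqref{ddc}}
The function $\beta(s)+\log s$ is entire, and $dd^c\log R(v)=\omega+Z_v$. As a function of $\log R$, the quantity $\beta(2\pi R)$ has first derivative $-e^{-2\pi R}$ and second derivative $2\pi Re^{-2\pi R}$. Together with \eqref{grad}, this gives Kudla's equation
\begin{equation}\label{green}
dd^cg_v+e^{-\pi\la v,v\ra}Z_v=\varphi(v).
\end{equation}
Here $\varphi(v)$ is the smooth $(1,1)$-form whose restriction to the tangent line with direction $\xi$ is
\[
\varphi(v)=\big(4\pi|\la v,\xi\ra|^2-1\big)\,e^{-\pi\|v\|_x^2}\,\omega .
\]

Write $\xi=a\xi_1+ib\xi_2$, where $\xi_1,\xi_2\in V_x^+$ are real unit vectors and $a^2+b^2=1$. Then $\varphi(v)/\omega$ is a convex combination of the two functions $(4\pi\la v,\xi_j\ra^2-1)e^{-\pi\|v\|_x^2}$. The Fourier transform of $(4\pi t^2-1)e^{-\pi t^2}$ on $\RR$ is its negative, and the Gaussian is its own transform. So $\widehat\varphi=-\varphi$, and the Poisson formula gives
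\[
\sum_v\big(m(v)+\widehat m(v)\big)\varphi(v)=0 .
\]
The series converges locally uniformly, and $\varphi(0)=-\omega$. Summing \eqref{green} over $v\ne0$ now yields \eqref{ddc}. \qed

\medskip
The partial sums of $-G_m$ decrease, and by \eqref{green} their $dd^c$ are locally bounded below by a fixed smooth form. So $-G_m$ is, at every point and not only almost everywhere, locally the sum of a psh function and a smooth function.

\section{Estimates at the cusps}\label{poles}

Let $T'\subset T$ be a level structure of index $I$. Let $\Lambda_1$ and $\Lambda_2$ be the multiples of $T'$ and of $T^*$ which have covolume one. Both are $\Gamma$-invariant. We put
\[
G=G_{\delta_{\Lambda_1}}+G_{\delta_{\Lambda_2}},
\]
so that by Proposition \ref{formula}
\begin{equation}\label{four}
G\ge0,\qquad dd^cG\le4\omega .
\end{equation}
In any dimension, a \emph{cusp} will be a point near which $Y$ is a smooth hypersurface $\{q=0\}$ with nontrivial local monodromy.

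\begin{prop}\label{pole}
There are $I_0>2^n$ and $c$, depending only on $n$, such that if $I\ge I_0$ then $\nu:=cI^{1/(2n)}$ is at least $8$, and near every cusp
\[
G\ge\nu\log|q|^{-2}-O(1).
\]
\end{prop}

The level structure enters only through the following lemma.

\begin{lemma}\label{small}
Let $\gamma\in\Gamma\setminus\{1\}$, and let $P$ be the image of $\gamma-1$, of dimension $r$. For all $x\in\D$,
\[
\covol_x(\Lambda_1\cap P)\,\covol_x(\Lambda_2\cap P)\le\big(I^{-1/n}\|\gamma-1\|_x\big)^r,
\]
where $\|\gamma-1\|_x$ is the operator norm.
\end{lemma}

\begin{proof}
Since $\gamma$ is an isometry, the kernel of $\gamma-1$ is $P^\perp$. So $\gamma-1$ embeds $T/(T\cap P^\perp)$ in $T'\cap P$ with finite index. By \eqref{dual},
\[
\covol_x(T'\cap P)\le\|\gamma-1\|_x^r\,\covol_x\big(T/(T\cap P^\perp)\big)=\|\gamma-1\|_x^r/\covol_x(T^*\cap P).
\]
Now $\covol T'\cdot\covol T^*=I$, so the product of the two factors used to rescale $T'$ and $T^*$ is $I^{-1/n}$.
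\end{proof}

\subsection{Proof of Proposition \ref{pole}}

We work in a punctured polydisc around the cusp, with local monodromy $\gamma$. Write $q=e^{2\pi iz}$ and $y=\operatorname{Im}z=\frac1{4\pi}\log|q|^{-2}$, and let $x$ be the period at a point with $y\ge1$. By the Schwarz lemma $d(x,\gamma x)\le C/y$. Hence the singular values of $\gamma$ for $\|\cdot\|_x$ lie in $[e^{-C/y},e^{C/y}]$.

Letting $y\to\infty$, we see that the eigenvalues of $\gamma$ have modulus one. By Kronecker's theorem $\gamma^\ell$ is unipotent for some $1\le\ell\le C$ (this is Borel's lemma). Since all terms of $G$ are nonnegative, we may bound it below by any partial sum.

\subsubsection{Monodromy of infinite order}
Let $u=\gamma^\ell\ne1$. Its singular values $s_1,\dots,s_n$ are permuted by $s\mapsto s^{-1}$, and its trace is $n$. So the Hilbert--Schmidt norm of $u-1$ satisfies
\[
\|u-1\|_{\rm HS}^2=\sum s_i^2-n=\tfrac12\sum(s_i-s_i^{-1})^2\le C/y^2 .
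\]
The rank $r$ of $u-1$ equals that of the skew-adjoint map $\log u$. It is therefore even, and $r\ge2$.

For large $y$, Lemma \ref{small} applied to $u$ shows that one of $\Lambda_1,\Lambda_2$ has a nonzero subgroup with $\covol_x\le CI^{-1/n}/y$. By \eqref{blich}, this subgroup contains at least $cI^{1/n}y-1$ nonzero vectors with $\|v\|_x\le1$. Each of them has $\la v,v\ra\le1$ and $R(v)\le1$, hence $g_v\ge e^{-\pi}\beta(2\pi)$. It follows that
\[
G\ge cI^{1/n}\log|q|^{-2}-O(1).
\]

\subsubsection{Monodromy of finite order}
Now $\gamma^\ell=1$. After the substitution $q=w^\ell$, the period map is single-valued, so it extends across $w=0$. The periods along $\{w=0\}$ are fixed by $\gamma$. Let $x$ be one of them; then $\|\gamma-1\|_x\le2$.

Let $P$ be the image of $\gamma-1$, so that $V=P\oplus P^\perp$. We have $P\neq0$. We also have $P\ne V$, since otherwise $I\le|\det(\gamma-1)|\le2^n$. Along $\{w=0\}$ the vector $\sigma$ is an eigenvector of $\gamma$, with constant eigenvalue. So it lies in $P_\CC$ or in $P_\CC^\perp$, and the other of these two spaces consists of Hodge vectors along all of $\{w=0\}$.

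By Lemma \ref{small} and \eqref{dual}, for $\Lambda=\Lambda_1$ or $\Lambda=\Lambda_2$ we have
\[
\covol_x(\Lambda^*\cap P^\perp)=\covol_x(\Lambda\cap P)\le(2I^{-1/n})^{r/2}\le\sqrt2\,I^{-1/(2n)} .
\]
One of these two groups consists of Hodge vectors, and both contribute to $G$. By \eqref{blich}, the sum $G$ therefore involves at least $cI^{1/(2n)}-1$ nonzero vectors with $\la v,v\ra\le1$ and $R(v)=O(|w|^2)$. For each of them
\[
g_v\ge e^{-\pi}\log|w|^{-2}-O(1)=\ell^{-1}e^{-\pi}\log|q|^{-2}-O(1).
\]
The proposition follows once $I_0$ is chosen large enough. \qed

\subsection{Proof of Theorem \ref{cusps}}

Let $S$ be a projective curve. The extension of $\omega$ by zero is a finite positive measure on $S$. Near a point of $Y$, write it as $dd^c\rho$ with $\rho$ subharmonic on a disc. By \eqref{four}, the function $4\rho-G$ is subharmonic and bounded above on a smaller punctured disc. So it extends subharmonically across the puncture.

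Consequently $G$ is integrable on $S$, and $4\omega-dd^cG$ is a positive measure on $S$ of total mass $4\vol U$. At a cusp, Proposition \ref{pole} gives $4\rho-G\le\nu\log|q|^2+O(1)$, so this measure has an atom of mass at least $\nu$ there. The number of cusps is thus at most $4\vol U/\nu$. \qed

\section{Negative curvature and torsion in homology}\label{tors}

\subsection{Filling in the cusps}

We first show that, when the level is large, the cusps may be ignored in curvature arguments.

\begin{prop}\label{curv}
Suppose that the family has a level structure of index $I\ge I_0$ and that its period map is generically immersive. Then $S$ is a projective manifold of general type. If $S$ is a curve of genus $g$, then $\vol U\le4(g-1)$.
\end{prop}

\begin{proof}
Let $k=\dim S$, and consider the singular volume form $\Omega=e^{-G/8}\omega^k$ on $U$. By \eqref{ricci} and \eqref{four},
\begin{equation}\label{half}
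dd^c\log\Omega\ge\tfrac12\omega
\end{equation}
where the period map is immersive. The inequality extends to all of $U$, because $\log\Omega$ is locally bounded above.

We claim that the density of $\Omega$ is bounded near each point where $Y$ is a smooth hypersurface $\{q=0\}$. If the local monodromy is trivial, then the period map extends, and the claim follows from $G\ge0$. At a cusp, the density of $\omega^k$ is $O(|q|^{-2})$ by the Schwarz lemma, while $e^{-G/8}=O(|q|^2)$ by Proposition \ref{pole}. This proves the claim.

The local psh functions $\log\Omega$ therefore extend across these points, and then across the rest of $Y$, which has codimension at least two. They define a singular metric on the canonical bundle $K_S$. Its curvature current is positive on $S$ and satisfies \eqref{half} on $U$.

If $S=\CC$, then $dd^c\log\Omega\ge\frac12\Omega$ on $\CC$. The Ahlfors--Schwarz lemma for singular metrics \cite[Lemma 3.2]{Dem}, applied on discs of radius tending to infinity, gives $\Omega=0$. This is false, so $S$ is projective.

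By Boucksom's criterion \cite[Theorem 1.2]{Bou}, a line bundle on $S$ is big if its class contains a closed positive current $\Theta$ whose absolutely continuous part has $\int\Theta_{\rm ac}^k>0$. So $K_S$ is big. When $k=1$, integrating \eqref{half} gives $2g-2\ge\frac12\vol U$.
\end{proof}

\subsection{Families without cusps}

If a family over a curve has no cusps, then it extends to $S$, and Theorem \ref{cusps} says nothing. In this case we create a large pole by choosing a suitable admissible measure.

\begin{prop}\label{compact}
Suppose that $U=S$ is a projective curve and that the family has a level structure of index $I$. Then $I\le C(1+\vol S)^{n+1}$.
\end{prop}

Write $|Z(m)|$ for the total mass of $Z(m)$ on $S$. Integrating \eqref{ddc} gives
\begin{equation}\label{mass}
|Z(m)|+|Z(\widehat m)|=\big(m(0)+\widehat m(0)\big)\vol S .
\end{equation}
We begin by finding a short Hodge vector. The lemma is a quantitative form of the jumping of Picard numbers in complete families \cite{BKPS}.

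\begin{lemma}\label{short}
There is $a=a(n)$ such that every $\Gamma$-invariant lattice $\Lambda$ of covolume one contains a vector $v\ne0$ which is Hodge at some point of $\widetilde S$ and has $\la v,v\ra\le a$.
\end{lemma}

\begin{proof}
Put $\mu_\Lambda(t)=|Z(\delta_{\sqrt t\Lambda})|$. This is the sum of $e^{-\pi t\la v,v\ra}$ over the points of $S$ and the nonzero Hodge vectors $v\in\Lambda$ at these points, counted with multiplicity. By \eqref{mass},
\begin{equation}\label{funct}
\mu_\Lambda(t)+t^{-n/2}\mu_{\Lambda^*}(1/t)=(1+t^{-n/2})\vol S .
\end{equation}
In particular $\mu_{\Lambda^*}(1)\le2\vol S$.

All nonzero multiples of a vector have the same divisor, and for $b>0$ we have
\[
\sum_{j\ge1}e^{-b(4j)^2}\le\frac14\sum_{j\ge1}e^{-bj^2}.
\]
Grouping the multiples of each primitive vector, we obtain $\mu_{\Lambda^*}(16)\le\frac14\mu_{\Lambda^*}(1)\le\frac12\vol S$. Then \eqref{funct} gives
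\[
\mu_\Lambda(1/16)\ge\vol S>0,\qquad\mu_\Lambda(1/32)\le(1+32^{n/2})\vol S .
\]
Comparing the two sums term by term, some Hodge vector $v$ satisfies $e^{\pi\la v,v\ra/32}\le1+32^{n/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{compact}]
We may assume that $I\ge2$. Let $J=\lfloor(I/2)^{1/(n+1)}\rfloor$. By Lemma \ref{short} there is a nonzero $v\in T$, Hodge at some point, with $\la v,v\ra\le a(\covol T)^{2/n}$.

Let $A$ be the image of $\{0,v,\dots,(2J-1)v\}$ in $T/T'$, and put
\[
f(w)=|A\cap(A+w)|/|A|\qquad(w\in T/T').
\]
This function is nonnegative and positive definite, with $f(0)=1$ and $\sum_wf(w)=|A|\le2J$. The set $A$ is either a subgroup or a progression with $2J$ distinct terms. In both cases $f(jv)\ge1/2$ for $|j|\le J$.

Choose $\lambda>0$ with $\covol(\lambda T')=2J$, and let
\[
m=\sum_{w\in T}f(w)\,\delta_{\lambda w}.
\]
Since $\Gamma$ acts trivially on $T/T'$, the measure $m$ is admissible. We have $m(0)=1$ and $\widehat m(0)=|A|/(2J)\le1$. For $|j|\le J$,
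\[
\la\lambda jv,\lambda jv\ra\le aJ^2(2J/I)^{2/n}\le a .
\]
The $2J$ vectors $\lambda jv$ with $0<|j|\le J$ therefore contribute at least $Je^{-\pi a}$ to $|Z(m)|$. By \eqref{mass} we get $Je^{-\pi a}\le2\vol S$. As $I<2(J+1)^{n+1}$, this proves the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{coinv}}

The group $H_0(\Gamma;T)=T/\sum_\gamma(\gamma-1)T$ is finitely generated. It is thus enough to bound the order $I$ of its finite quotients, and we may assume that $I\ge I_0$. Proposition \ref{curv} then gives $\vol U\le4(g-1)$.

If there is at least one cusp, Theorem \ref{cusps} yields $I^{1/(2n)}\le C\vol U\le Cg$. If there is none, the family extends to $S$, and Proposition \ref{compact} yields $I\le C(g+1)^{n+1}$. \qed

\section{Brauer groups, Picard lattices and moduli spaces}\label{appl}

\subsection{Discriminants from coinvariants}

We will use Jordan's theorem that $\mathrm{GL}_n(\ZZ)$ has only finitely many conjugacy classes of finite subgroups.

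\begin{lemma}\label{disc}
Let $L$ be a nondegenerate integral lattice of rank at most $n$, and let $\Gamma$ be a group of isometries of $L$ acting trivially on $L^*/L$. Suppose that $L_\QQ=V_\QQ\oplus W$ is an invariant orthogonal splitting and that $\Gamma$ acts on $W$ through a finite group. Put $M=L\cap(W^\Gamma)^\perp$ and $T=M^*\cap V_\QQ$. Then
\[
|\disc M|\le C\,|H_0(\Gamma;T)| .
\]
\end{lemma}

\begin{proof}
The subspace $W^\Gamma$ is nondegenerate, because the action on $W$ is finite. Let $p$ be the orthogonal projection onto $M_\QQ$. As $M$ is primitive, $M^*=p(L^*)$. For $v\in L^*$ the vector $v-p(v)$ is invariant, so
\[
(\gamma-1)p(v)=(\gamma-1)v\in L\cap M_\QQ=M .
\]
Hence $M^*/M$ is a quotient of $H_0(\Gamma;M^*)$. We have an exact sequence
\[
H_0(\Gamma;T)\to H_0(\Gamma;M^*)\to H_0(\Gamma;M^*/T)\to0 .
\]
On the free module $M^*/T$, the group $\Gamma$ acts through a finite group $F$ without nonzero invariants. So the last term is killed by $|F|$, and its order is at most $|F|^n\le C$.
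\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{pfmain}

Spread $X$ out to a smooth projective family over an open subset $U$ of the curve. Let $H$ be the second integral cohomology of a very general fibre, with the negative of the intersection form. It is unimodular of rank $22$.

The Picard lattice $N\subset H$ of this fibre is identified with $\Pic(\overline X)$, up to the sign of the form. The groups $\pi_1(U)$ and $\Gal(\overline K/K)$ act on $N$ through the same finite group. Since $X$ is not isotrivial, the Torelli theorem shows that the period map is not constant. Thus $N^\perp$ is a transcendental family, of rank $n\le21$.

\subsubsection{The Brauer group}
The Kummer sequence and the comparison theorem give
\[
\Br(\overline X)=(H/N)\otimes\QQ/\ZZ=\Hom(N^\perp,\QQ/\ZZ).
\]
The Galois action is given by the monodromy, as $K$ contains the roots of unity. So $\Br(\overline X)^{\Gal(\overline K/K)}$ is dual to $H_0(\pi_1(U);N^\perp)$. By Theorem \ref{coinv} its order is at most $C(g+1)^{42}$.

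The Hochschild--Serre spectral sequence gives
\begin{equation}\label{HS}
|\Br(X)/\Br_0(X)|\le\big|H^1(K,\Pic\overline X)\big|\cdot\big|\Br(\overline X)^{\Gal(\overline K/K)}\big| .
\end{equation}
The first factor is the order of $H^1(F,N)$ for a finite subgroup $F$ of $\mathrm{GL}(N)$, so it is absolutely bounded. Finally $\Br(K)=0$ by Tsen's theorem, which proves the first inequality.

\subsubsection{The Picard lattice}
Since $\Br(K)=0$, we have $\Pic(X)=N^{\pi_1(U)}$. This is a primitive nondegenerate sublattice of the unimodular lattice $H$. Up to sign, its discriminant equals that of its orthogonal complement $M$. Lemma \ref{disc} with $L=H$ and $W=N_\QQ$, followed by Theorem \ref{coinv}, gives $|\disc M|\le C(g+1)^{42}$. The last assertion holds because there are only finitely many integral lattices of given rank and nonzero discriminant. \qed

\subsection{Proofs of the corollaries}

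\subsubsection{Corollary \ref{fg}}
Let $k$ be the algebraic closure of $\QQ$ in $K$, embedded in $\CC$. Fix a smooth projective model $B\subset\PP^s_k$ of $K$. Its general linear curve sections have a genus $g$ which does not depend on $X$.

As in \ref{pfmain}, the surface $X$ defines a transcendental family $N^\perp$ on an open subset of $B_\CC$. The Galois invariants in $\Br(\overline X)$ are in particular invariant under the monodromy group $\Gamma$. So their number is at most $|H_0(\Gamma;N^\perp)|$.

Restrict the family to a general linear curve section. The period map remains nonconstant, and by the Lefschetz theorem the monodromy group is still $\Gamma$. The vectors which are Hodge all along the curve form a positive definite $\Gamma$-invariant subspace. By Lemma \ref{fixed} they are Hodge everywhere, so the restricted family is transcendental. We conclude by Theorem \ref{coinv} and \eqref{HS}, which holds over any field of characteristic zero. \qed

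\subsubsection{Corollary \ref{FM}}
Over a curve $U$ where both $E$ and $E'$ have good reduction, consider the local system
\[
T=\Hom\big(H_1(E;\ZZ),H_1(E';\ZZ)\big)
\]
with the determinant form. It is a family of rank $4$, whose Hodge vectors at a point are the homomorphisms between the fibres. If $E$ and $E'$ are not geometrically isogenous, it is transcendental. An isomorphism $E[N]\to E'[N]$ gives an invariant element of order $N$ in $T\otimes\QQ/\ZZ=\Hom(T^*,\QQ/\ZZ)$. Hence $N\le|H_0(\Gamma;T^*)|\le C(g+1)^8$. \qed

\subsection{Proof of Theorem \ref{GGL}}

Let $f:S\to\overline\M_L$ be either an entire curve or a resolution of the closure of a subvariety of positive dimension. Assume that $f$ is not constant and that its image is not contained in $\Exc_L\cup(\overline\M_L\setminus\M_L)$. By Proposition \ref{curv}, it is enough to construct on some $U\subset S$ a transcendental family with generically immersive period map and a level structure of index at least $I_0$. Some care is needed because $f$ may take its values in the branch locus of $\D^+\to\M_L$.

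\subsubsection{Lifting the map}
Let $\M'\to\M_L$ be the finite cover given by a torsion-free subgroup of finite index in $\Gamma_L$. The Zariski closure of $f(S)$ has a dense Zariski open subset $Z\subset\M_L$ over which its reduced preimage in $\M'$ is \'etale. Put $U=f^{-1}(Z)$. Then $f$ lifts to a holomorphic map $x:\widetilde U\to\D^+$, which is generically immersive.

By Baire's theorem and analytic continuation, for every deck transformation $\delta$ there is a $\gamma\in\Gamma_L$ with $x\circ\delta=\gamma\circ x$. Let $\Gamma$ be the group of all $\gamma$ arising in this way.

Let $W\subset L_\QQ$ be the space of rational vectors which are Hodge on all of $x(\widetilde U)$, and let $V_\QQ=W^\perp$. Both are $\Gamma$-invariant. The action on $W$ is finite because $W$ is positive definite. Let $M$ and $T$ be as in Lemma \ref{disc}. Since $x(\widetilde U)\subset\PP(M_\CC)$, our assumption on $f$ gives $|\disc M|>D_0$. For a suitable $D_0=D_0(n)$, the lemma then shows that $H_0(\Gamma;T)$ has a finite quotient of order $I\ge I_0>2^n$.

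\subsubsection{The monodromy representation}
It remains to see that the restriction of $\gamma$ to $V_\QQ$ depends only on $\delta$. Suppose that $\gamma\in\Gamma$ fixes $x(\widetilde U)$ pointwise. Then $\gamma$ has finite order, and it multiplies $\sigma$ by a constant root of unity $\zeta$.

If $\zeta\neq1$, every vector of $V_\QQ$ fixed by $\gamma$ is orthogonal to $\sigma$. It lies in $W$, so it is zero. Then $\gamma-1$ is invertible on $V_\QQ$, and $I\le|\det(\gamma-1)|_{V_\QQ}|\le2^n$, a contradiction.

So $\zeta=1$. Now $(\gamma-1)V_\QQ$ is orthogonal to $\sigma$, hence zero for the same reason. Thus $\delta\mapsto\gamma|_{V_\QQ}$ is a representation of $\pi_1(U)$. Together with $x$, it defines a transcendental family with a level structure of index $I$, as required.

\subsubsection{Conclusion}
Proposition \ref{curv} now shows that $S\ne\CC$ and that $S$ is of general type, which proves (i) and (ii). Finally, $\mathcal F_{2d}$ is birational to $\M_L$ for a lattice $L$ of rank $21$ with $|\disc L|=2d$. This gives the last assertion. \qed

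\end{document}
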